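\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qp}{\mathbf{Q}^{\mathrm{pub}}}
\newcommand{\Qs}{\mathbf{Q}^{*}}
\newcommand{\HD}{\mathrm{HD}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\title{On the Quantum Communication Complexity\\ of Symmetric Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the quantum communication complexity of every symmetric-xor function up to a constant factor, for every error $\eps$. In particular, with shared randomness, deciding whether two long strings are within Hamming distance $k$ takes $\Theta(k+\log(1/\eps))$ qubits, whereas it takes $\Theta(k\log(k/\eps))$ bits. This closes the gaps left in \cite{HSZZ06,ZS09}. We also determine the bounded-error quantum complexity of every permutation-invariant function of two $n$-bit strings, up to a constant factor and an additive $O(\log n)$. Both results rest on a general theorem: $T$ calls to a bounded-error protocol of cost $c$ can be simulated with error $\eps$ using $O(c(T+\log(1/\eps)))$ qubits.
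\end{abstract}

\section{Introduction}

A basic goal of communication complexity is to find out how much two players gain by exchanging qubits instead of bits. Quantum lower bounds usually come from matrix analysis, and quantum protocols usually come from running a quantum algorithm in a distributed way. The two rarely match exactly, because the protocols pay logarithmic factors for sending indices and for reducing the error of subroutines.

Here we study \emph{permutation-invariant} functions, which are the functions of $x,y\in\{0,1\}^n$ that are unaffected when one permutation is applied to both strings. They include disjointness, equality and gap Hamming distance, as well as all symmetric-and functions $f(|x\wedge y|)$ and all symmetric-xor functions $f(|x\oplus y|)$. The standard symmetric-xor function is $\HD_k$, which asks whether $|x\oplus y|\le k$.

For symmetric-and functions, the quantum complexity is known up to a constant factor \cite{Raz03,AA05,Sur24}. The other cases have remained open. For $\HD_k$, Huang, Shi, Zhang and Zhu \cite{HSZZ06} proved a quantum lower bound of $\Omega(k)$ and a classical upper bound of $O(k\log k)$. Sa\u{g}lam \cite{Sag18} showed that the latter is classically optimal, and to our knowledge no better quantum protocol was known. Zhang and Shi \cite{ZS09} handled all symmetric-xor functions up to polylogarithmic factors. The general class was introduced in \cite{GKS16}, and its quantum complexity was determined up to polylogarithmic factors in \cite{GHYY24}. The best current bounds, due to Huang and Ye \cite{HY26}, are a factor $O(\log n)$ apart. (They hold for any fixed alphabet, while we treat bit strings only.)

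We prove the following.
\begin{itemize}
\item Theorems~\ref{thm:test} and~\ref{thm:oracle}: bounded-error quantum protocols can be used as subroutines with constant overhead, and the final error $\eps$ enters only through an additive $\log(1/\eps)$.
\item Theorem~\ref{thm:pi}: a formula for the quantum complexity of all permutation-invariant functions, total or partial, tight up to a constant factor and an additive $O(\log n)$.
\item Theorem~\ref{thm:xor}: the quantum complexity of all symmetric-xor functions up to a constant factor, for every error, with or without shared randomness or entanglement.
\end{itemize}

We then draw three consequences.
\begin{itemize}
\item Corollary~\ref{cor:hd}: $\HD_k$ takes $\Theta(k+\log(1/\eps))$ qubits. So quantum protocols do beat classical ones for this problem, and quadratically when $\eps=2^{-k}$.
\item Corollary~\ref{cor:copies}: $k$ copies of any function cost at most $O(k)$ times one copy, even with error $2^{-k}$. This is false classically \cite{BB19,HR24}.
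\item Corollary~\ref{cor:norm}: tight bounds on the logarithm of the approximate $L_1$ norm of symmetric functions, removing the logarithmic gaps in \cite{AFK17}.
\end{itemize}

The proofs combine (i) the passage between xor and and functions on strings of fixed weight, and (ii) a way of removing noise from subroutines. For (i), once $|x|$ and $|y|$ are fixed, the identity $|x\oplus y|=|x|+|y|-2|x\wedge y|$ lets us read a single unknown either as a distance or as an intersection size. Ada, Fawzi and Kulkarni \cite{AFK17} used this to carry matrix bounds for symmetric-and functions over to Fourier analysis, and it also underlies the lower bounds of \cite{HSZZ06,ZS09}. We use it in both directions. The lower bound reads the unknown as an intersection size and, like \cite{GHYY24}, applies the pattern matrix method \cite{She11}. The protocols also read it as a distance, so that they can hash.

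Ingredient (ii) builds on the transducers of Belovs, Jeffery and Yolcu \cite{BJY24}, and our walk on a half-line is a form of the purifier of Belovs and Jeffery \cite{BJ26}. Those works compose quantum algorithms with constant overhead at constant error. We show that two players can run such a walk with constant overhead per step, and that the dependence on the error can be made additive. That dependence is a factor $1/\eps^2$ in \cite{BJY24} and a factor $\log(1/\eps)$ in \cite{ADS+26}. The additive bound parallels Sherstov's theorem on robust polynomials \cite{She13}.

\section{Preliminaries}

\subsection*{General notation}

Logarithms are binary and $n\ge2$. We identify a string $x\in\{0,1\}^n$ with a subset of $[n]$, and write $|x|$ for its size and $\bar x$ for its complement. A symmetric function $f$ on $\{0,1\}^n$ is also viewed as a function on $\{0,\dots,n\}$. Following \cite{ZS09,AFH12}, up to conventions near $n/2$, let
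\[
r(f)=\min\{r\ge0: f(i)=f(i+2)\text{ for all } r\le i\le n-r-2\}.
\]
Thus $r(f)=0$ only for the constant functions, parity and its negation.

\subsection*{Matrix analysis}

For a matrix $P$, let $\gamma_2(P)$ be the minimum of $\max_x\|u_x\|\cdot\max_y\|v_y\|$ over all factorizations $P(x,y)=\langle u_x,v_y\rangle$. Let $x$ and $y$ be independent random indices, and let $H(x,y)$ be a complex kernel with operator norm $\|H\|$ between the corresponding $L^2$ spaces. Expanding the inner product and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:dual}
|\E[P(x,y)H(x,y)]|\le\gamma_2(P)\,\|H\|.
\end{equation}

\subsection*{Approximation theory}

For $f:\{0,1\}^n\to\{0,1\}$, we write $\|\hat f\|_{1,\eps}$ for the least sum of absolute Fourier coefficients of a real function that is pointwise within $\eps$ of $f$. We need the degree bound of Nayak and Wu for two adjacent weights.

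\begin{theorem}[\cite{NW99}]\label{thm:nw}
Let $u,v\ge0$ and $h=u+v+1$. Suppose that a polynomial takes values in $[-2/5,7/5]$ on $\{0,1\}^h$, is at most $2/5$ on one of the Hamming weights $u,u+1$, and is at least $3/5$ on the other. Then its degree is $\Omega(\sqrt{(u+1)(v+1)})$.
\end{theorem}

\subsection*{Two-party functions}

Two-party functions may be partial, and Bob produces the output. We write $\Q_\eps(F)$, $\Qp_\eps(F)$ and $\Qs_\eps(F)$ for the number of qubits needed to compute $F$ with error $\eps$ when the players share nothing, randomness, and arbitrary entanglement, respectively. The default error is $1/3$. We have $\Qs_\eps\le\Qp_\eps\le\Q_\eps$. On $n$-bit inputs, Newman's argument \cite{New91} gives $\Q_{2\eps}\le\Qp_\eps+O(\log(n/\eps))$. Equality of $\ell$-bit strings has $\Q=\Omega(\log\ell)$ \cite{Kre95}.

\begin{proposition}[Folklore, cf.\ \cite{LS09}]\label{prop:accept}
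The acceptance probability of a $q$-qubit protocol with shared state $\psi$ has the form
\[
P(x,y)=\sum_{m=1}^{4^q}\bra\psi A^m_x\otimes B^m_y\ket\psi,\qquad 0\le A^m_x,B^m_y\le I.
\]
In particular, $\gamma_2(P)\le4^q$.
\end{proposition}
\begin{proof}
Teleport the messages, so that $2q$ classical bits are sent. The probability of seeing transcript $m$ and accepting is $\|(K\otimes L)\psi\|^2$ for contractions $K$ and $L$ that depend on $(m,x)$ and $(m,y)$, respectively. Each term of the sum is the inner product of $(A^m_x\otimes I)\psi$ and $(I\otimes B^m_y)\psi$, which have norm at most $1$.
\end{proof}

\begin{proposition}[Folklore]\label{prop:hd1}
$\Qp(\HD_1)=O(1)$.
\end{proposition}
\begin{proof}
Split the coordinates into two parts at random, and compare a random parity on each part. Both comparisons fail with probability $0$ if $|x\oplus y|\le1$, and with probability at least $1/8$ otherwise. Repeat $O(1)$ times.
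\end{proof}

The \emph{table} of $(x,y)$ is $\tau=(\tau_{11},\tau_{10},\tau_{01},\tau_{00})$, where $\tau_{\alpha\beta}$ counts the $i$ with $(x_i,y_i)=(\alpha,\beta)$. A function $F$ is permutation-invariant if its value, and whether it is defined, depend only on the table. A \emph{conflict} of $F$ is a pair of tables $\tau,\tau'$ with the same $|x|$ and the same $|y|$, on which $F$ is defined and takes different values. To a conflict we attach the following numbers:
\begin{itemize}
\item the integer $g\ge1$ with $\tau'-\tau=\pm g(1,-1,-1,1)$;
\item the two smallest entries $n_1\le n_2$ of $(\tau+\tau')/2$;
\item the numbers $\min\{|x|,|\bar x|\}$ and $\min\{|y|,|\bar y|\}$, sorted as $a\le b$.
\end{itemize}
We define
\[
\mu(F)=\max_{\text{conflicts}}\ \frac{\sqrt{n_1n_2}}{g}\,\log\frac{2b}{a},
\]
with $\mu(F)=0$ if there is no conflict. Without the logarithm, this is essentially the measure of \cite{GHYY24}. Huang and Ye \cite{HY26} observed that some logarithmic factor is needed.

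\subsection*{Two-party circuits}

A \emph{shared qubit} is a pair of qubits, one for each player, that stays in the span of $\ket{00}$ and $\ket{11}$. We treat it as a single qubit. A \emph{circuit} acts on Alice's qubits, Bob's qubits and shared qubits. Two kinds of gates are \emph{free}:
\begin{itemize}
\item a unitary on one player's qubits, which may depend on that player's input and may be controlled by the shared qubits;
\item an input-independent permutation of the basis states of the shared qubits.
\end{itemize}
Swapping a shared qubit with a private one has cost $1$. To perform such a swap, the other player sends over their half and then gets it back. So a circuit of cost $T$ gives a protocol with $2T$ qubits, and conversely a $T$-qubit protocol with deferred measurements is a circuit of cost $2T$.

The following facts are immediate. A fixed gate on $O(1)$ qubits of any kind costs $O(1)$. Inverting a circuit, or controlling it by a shared qubit, multiplies its cost by $O(1)$. A conjunction of three conditions, on the basis states of Alice's, Bob's and the shared qubits, can be computed into a shared flag at cost $O(1)$. We suppress scratch qubits that are returned exactly to $\ket0$.

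A \emph{reflection} is a Hermitian unitary. We sometimes give a circuit an \emph{ideal gate} $R$. This means that it may apply the reflection $R$ to fixed registers, controlled by a shared qubit, at cost $1$. A \emph{test} for $R$ is a circuit $V=V^\dagger$, acting on these registers and on an ancilla register $\mathsf K$, such that
\[
A=(I\otimes\bra0_{\mathsf K})\,V\,(I\otimes\ket0_{\mathsf K})
\]
has no eigenvalue in $(-1/2,1/2)$ and $\sgn(A)=R$. Both $R$ and $V$ may depend on the inputs.

For $M$ a power of $4$, let $\ket{\Phi_M}$ be the uniform superposition on $\log M$ shared qubits, which costs $O(\log M)$ to prepare. Let $D_M=2\ket{\Phi_M}\bra{\Phi_M}-I$. The idea of testing for such a state with an expander is from \cite{AHL+14}, and was applied to distributed search in \cite{CCH+22}.

\begin{proposition}\label{prop:uniform}
$D_M$ has a test of cost $O(1)$.
\end{proposition}
\begin{proof}
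The Margulis--Gabber--Galil expander gives $8$ permutations of $[M]$ whose average has norm at most $5\sqrt2/8$ on $\Phi_M^\perp$ \cite[Theorem 8.2]{HLW06}. The average $B$ of their $2^{18}$ six-fold products $\pi_k$ has norm at most $1/2$ there. Let $W$ be the free gate $\sum_k\pi_k\otimes\ket k\bra k$, conjugated by Hadamard gates on the $18$ shared ancillas holding $k$. Then $V=W^\dagger(I\otimes(2\ket0\bra0-I))W$ has $A=2B^\dagger B-I$, which is $1$ on $\Phi_M$ and at most $-1/2$ on $\Phi_M^\perp$.
\end{proof}

\begin{theorem}[\cite{BHMT02}]\label{thm:bhmt}
Let $O$ be a diagonal $\pm1$ matrix of order $M$ in which a fraction $p$ of the diagonal entries is $-1$. From $\ket{\Phi_M}$, one can estimate $\sqrt p$ to within $\delta$ with probability at least $8/\pi^2$, using $O(1/\delta)$ controlled applications of $O$ and $D_M$. All other gates act only on the control register.
\end{theorem}

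\section{Main Results}

\begin{theorem}\label{thm:test}
Let $C$ be a circuit of cost at most $T\ge1$ that uses an ideal gate $R$ and $O(1)$ other ideal gates. Suppose that $R$ has a test of cost at most $c\ge1$, which may use the other ideal gates. Then for every $0<\eps<1/2$ there is a circuit $C'$ of cost $O(c(T+\log(1/\eps)))$ that does not use $R$ and satisfies
\[
\|C'(\xi\otimes\ket0)-(C\xi)\otimes\ket0\|\le\eps
\]
for all inputs and all unit vectors $\xi$.
\end{theorem}
\begin{proof}
A controlled test is a test for the controlled gate. So we may regard $R$ as an uncontrolled reflection on the whole space $\mathcal H$ of $C$, with test $V$, ancilla $\mathsf K$ and block $A$. By inserting pairs $RR=I$ and increasing $T$ by a constant factor, we can write
\[
C=U_{T-1}R\cdots U_1R\,U_0R,
\]
where each $U_t$ avoids $R$ and has at most one gate that is not free. If $t$ is stored in a shared register, then $\sum_t\ket t\bra t\otimes U_t$ costs $O(1)$. Indeed, free gates controlled by $t$ are free, and free swaps turn the remaining gate into one of $O(1)$ fixed gates on fixed qubits.

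\medskip\noindent\emph{A walk:}
Add a shared register $t\in\mathbb Z_T$ and a counter $j\ge0$ held by Alice. Let $S$ be the following unitary, which costs $O(c)$.
\begin{enumerate}
\item Apply $(-1)^jV$.
\item If $\mathsf K\ne0$, exchange the counter values $2i$ and $2i+1$ for all $i\ge0$. If $\mathsf K=0$, exchange $2i+1$ and $2i+2$ for all $i\ge0$.
\item If $j=0$ and $\mathsf K=0$, apply $U_t$ and then add $1$ to $t$.
\end{enumerate}
Let $\Pi$ project onto the subspace $t=j=\mathsf K=0$, which we identify with $\mathcal H$. Define the first-return operators and their generating function by
\[
\Theta_m=\Pi S\big((I-\Pi)S\big)^{m-1}\Pi,\qquad \Theta(z)=\sum_{m\ge1}\Theta_mz^m.
\]
We claim that $\Theta$ extends analytically to $\mathcal D=\{|z|<1\}\cup\{|z-1|<1/8\}$, and that
\begin{equation}\label{eq:theta}
\|\Theta(z)\|\le2^T\text{ on }\mathcal D,\qquad \Theta(1)=C.
\end{equation}

Let $\xi$ be a unit eigenvector of $A$ with eigenvalue $\lambda$, taken with $\mathsf K=0$, and let $s=\sqrt{1-\lambda^2}$. Since $V$ is a reflection, there is a unit vector $\eta$ supported on $\mathsf K\neq0$ with $V\xi=\lambda\xi+s\eta$ and $V\eta=s\xi-\lambda\eta$. (If $s=0$, then $\eta$ is not needed.) View $j$ as a site on a half-line. Say that a particle at site $j$ arrives from the left if it is in state $\xi$ with $j$ even or in state $\eta$ with $j$ odd, and from the right otherwise. Under steps 1 and 2, a particle arriving from the left is sent back with amplitude $\lambda$, and one arriving from the right is sent back with amplitude $-\lambda$. Either one passes through with amplitude $(-1)^js$. Step 3 is triggered exactly when the particle is sent left from site $0$.

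Let $\phi=\phi(z,\lambda)$ be the generating function of the paths that arrive at a site from the left and stop when they are first sent left from it. Such a path passes through each site an even number of times, so $\phi$ does not depend on the site. The path is either sent back at once, or it passes through, makes one or more excursions to the right, and passes back. Hence
\begin{equation}\label{eq:phi}
\phi=\lambda z+s^2z^2\phi\sum_{i\ge0}(-\lambda z\phi)^i=z\,\frac{\lambda+z\phi}{1+\lambda z\phi}.
\end{equation}
A return to $\Pi$ goes through the values of $t$ in order, so
\[
\Theta(z)=U_{T-1}\,\phi(z,A)\cdots U_0\,\phi(z,A).
\]
Iterating \eqref{eq:phi} from $0$ converges to $\phi$ coefficientwise, and every iterate is analytic and bounded by $1$ on $|z|<1$. So $|\phi|\le1$ there. Equation \eqref{eq:phi} also says that $\phi^2-2u\phi-1=0$, where $u=(z^2-1)/(2\lambda z)$. For real $0<z<1$, the only root of modulus at most $1$ is
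\[
\phi=u+\sgn(\lambda)\sqrt{1+u^2}.
\]
Since $|\lambda|\ge1/2$, we have $|u|<1/3$ when $|z-1|<1/8$. So this formula continues $\phi$ to $\mathcal D$, with $|\phi|\le2$ and $\phi(1,\lambda)=\sgn(\lambda)$. This proves \eqref{eq:theta}.

\medskip\noindent\emph{Summing the series at $z=1$:}
We use Euler summation. Let $\rho=1.001$. The map $w\mapsto w/(2-w)$ sends the disc $|w|\le\rho$ into $\mathcal D$. Indeed, if $\operatorname{Re}w<1$, then the image has modulus less than $1$. Otherwise $|w-1|^2\le\rho^2-1$, and the image is within $0.1$ of $1$. So $\Psi(w)=\Theta(w/(2-w))$ has Taylor coefficients $\|\Psi_i\|\le2^T\rho^{-i}$, and their sum is $C$. Now $(w/(2-w))^m$ is the generating function of the time of the $m$th head in a sequence of fair coin flips. Therefore
\[
\sum_{i\le N}\Psi_i=\sum_{m\ge1}\Pr[\Bin(N,1/2)\ge m]\,\Theta_m.
\]
Choose $N$ uniformly from $\{N_0,\dots,2N_0-1\}$, and let $X\sim\Bin(N,1/2)$. For a suitable $N_0=O(T+\log(1/\delta))$, we get
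\begin{equation}\label{eq:euler}
\Big\|\E\sum_{m=1}^X\Theta_m-C\Big\|\le\delta.
\end{equation}
Let $p$ be the distribution of $X$. Since $\sum_{N}\binom Ni2^{-N}=2$ for every $i$, we have $\|p\|_2^2\le\max_ip(i)\le2/N_0$.

\medskip\noindent\emph{The circuit:}
Let $L=2N_0$. Alice adds a register with basis $\{0,\dots,L-1,\star\}$ and prepares the uniform superposition over $\{0,\dots,L-1\}$. In round $i=0,\dots,L-1$, the players exchange the values $i$ and $\star$ on the range of $\Pi$, and then apply $S$ controlled on $\star$. These rounds cost $O(cL)$, and the counter never exceeds $L$, so it can be truncated. A vector of $\mathcal H$ that starts with value $i'$ contributes its image under $\Theta_{i-i'}$ to each value $i>i'$, and contributes nothing to the values $i\le i'$. Finally, Alice applies a unitary that takes $p/\|p\|_2$ to $\ket0$. The block of this circuit in which all added registers start and end at $0$ is
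\[
\kappa\cdot\E\sum_{m=1}^X\Theta_m,\qquad\text{where }\kappa=\frac1{\sqrt L\,\|p\|_2}\ge\frac12.
\]
By rotating one more qubit, Alice lowers $\kappa$ to exactly $1/2$. Call the resulting circuit $W$ and its block $B$. By \eqref{eq:euler}, $\|B-C/2\|\le\delta$.

We finish with one round of oblivious amplitude amplification \cite{BCC+15}. Let $Z$ be the reflection about the subspace where all added registers are $0$, and let $C'=-WZW^\dagger ZW$. Its block is $3B-4BB^\dagger B$, which is within $O(\delta)$ of $C$. As $C$ and $C'$ are unitary, $\|C'(\xi\otimes\ket0)-(C\xi)\otimes\ket0\|^2=O(\delta)$. Take $\delta$ to be a small multiple of $\eps^2$.
\end{proof}

A protocol with public coins is not yet a test, because the coins must be put in superposition. We deal with this by applying the theorem more than once.

\begin{theorem}\label{thm:oracle}
Let $\Qp(G)\le c$, where $c\ge1$, and let $0<\eps<1/2$.
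\begin{enumerate}
\item[(a)] Suppose that the players hold instances $(x_i,y_i)$, $i\in[M]$, in the domain of $G$. Let $C$ be a circuit of cost $T\ge1$ with the ideal gates $D_M$ and $O:\ket i\mapsto(-1)^{G(x_i,y_i)}\ket i$ on a shared register. With shared randomness and $O(c(T+\log(1/\eps))+\log M)$ qubits, they can sample the outcome of measuring $C\ket0$ to within statistical distance $\eps$.
\item[(b)] Suppose that $F(x,y)$ is computed by a decision tree of depth $T$ in which each node $i$ asks for $G(x_i,y_i)$. Here $x_i$ depends only on $x$, $y_i$ depends only on $y$, and $(x_i,y_i)$ is in the domain of $G$. Then $\Qp_\eps(F)=O(c(T+\log(1/\eps)))$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) Take a protocol for $G$ with error $1/8$, cost $O(c)$ and a fixed schedule of messages. The players publicly draw $M'$ independent coin strings for it, where $M'$ is the least power of $4$ above $32\ln(4M/\eps)$. By Hoeffding's inequality, except with probability $\eps/4$, the error on every instance averaged over these strings is at most $1/4$. Assume that this holds.

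The players prepare $\ket{\Phi_{M'}}$ in a new shared register, at cost $O(\log M')$. Let $\Lambda=\ket{\Phi_{M'}}\bra{\Phi_{M'}}$. Replacing $O$ by
\[
R=O\otimes\Lambda+I\otimes(I-\Lambda)
\]
does not change the outcome. We give a test for $R$ that uses $D_{M'}$ as an ideal gate. Let $W$ run the protocol in an ancilla, on the instance and the coin string named by the two shared registers. Let $Z$ be the Pauli $Z$ gate on its output qubit. The test uses $D_{M'}$ to compute the projector $\Lambda$ into an ancilla flag, applies $W^\dagger ZW$ if the flag is set, and reverses the computation of the flag. This circuit is Hermitian and costs $O(c)$. Its block is
\[
\sum_i(1-2p_i)\ket i\bra i\otimes\Lambda+I\otimes(I-\Lambda),
\]
where $p_i$ is the average probability of output $1$ on instance $i$. Since $|p_i-G(x_i,y_i)|\le1/4$, it is a test for $R$.

Apply Theorem~\ref{thm:test} with error $\eps/4$ to remove $R$. Then apply it twice more, with the tests of Proposition~\ref{prop:uniform}, to remove $D_M$ and $D_{M'}$.

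(b) Index the instances by the nodes, repeating one of them if needed, so that $\log M=O(T)$. The players keep the answers in shared qubits. The current node is then computed and erased by free permutations, and the next answer is obtained from a controlled $O$ and two Hadamard gates. This circuit costs $O(T)$, so (a) applies.
\end{proof}

\begin{theorem}\label{thm:pi}
Let $F$ be a permutation-invariant function, total or partial, of two $n$-bit strings. Then
\[
\Omega(\mu(F))\le\Qs(F)\le\Q(F)\le O(\mu(F)+\log n).
\]
\end{theorem}
\begin{proof}
Complementing an input or exchanging the players only permutes the entries of the tables. So whenever the weights are fixed, we may assume that $|x|=a\le|y|=b\le n/2$. Then
\begin{equation}\label{eq:table}
\tau_{11}+\tau_{10}=a,\qquad\tau_{01}-\tau_{10}=b-a,\qquad\tau_{00}-\tau_{11}=n-a-b\ge b-a.
\end{equation}
In particular, the smallest entry is found in position $11$ or $10$.

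\medskip\noindent\emph{Lower bound:}
Let $P$ be any matrix with entries in $[-1/3,4/3]$ that is within $1/3$ of $F$ on the domain of $F$. We show that
\begin{equation}\label{eq:gamma}
\log\gamma_2(P)\ge\Omega(\mu(F))-O(1).
\end{equation}
By Proposition~\ref{prop:accept} this suffices, since a conflict can be realized with a single $y$ and so forces $\Qs(F)\ge1$.

Fix a conflict, and let $\sigma$ be the entrywise minimum of its two tables. The tables are $\sigma+g(0,1,1,0)$ and $\sigma+g(1,0,0,1)$. Suppose that the integers $u,v\ge0$, $h=u+v+1$ and $\beta\ge2$ satisfy, entrywise,
\begin{equation}\label{eq:fit}
g\cdot\big(u,\ v,\ (\beta-1)h+v,\ (\beta-1)h+u\big)\le\sigma.
\end{equation}
We embed a pattern matrix with $h$ blocks. A block has $2\beta$ coordinates $(j,w)\in[\beta]\times\{0,1\}$. Alice has a single $1$ in the block, at a position $(j,w)$ of her choice. Bob chooses $s\in\{0,1\}^\beta$ and puts $s_{j'}\oplus w'$ at each position $(j',w')$. Let $z\in\{0,1\}^h$ list the bits $s_j\oplus w$ of the blocks. After repeating each coordinate $g$ times, the table is
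\[
g\cdot\big(|z|,\ h-|z|,\ \beta h-|z|,\ (\beta-1)h+|z|\big).
\]
By \eqref{eq:fit}, we can append fixed coordinates so that $|z|=u$ and $|z|=u+1$ give the two tables of the conflict.

Let $p(z)$ be the average of $P$ over the choices that produce $z$, and let $p_k$ be the part of degree $k$ in its Fourier expansion. Let $H_i=(-1)^{s_j+w}$ be the kernel of block $i$. For uniformly random choices and any complex $\zeta$,
\[
\E\Big[P\cdot\prod_{i=1}^h\big(1+\zeta(-1)^{z_i}H_i\big)\Big]=\sum_k\zeta^kp_k(z),
\]
because the two sides agree at $\zeta=1$ and the coefficient of $\zeta^k$ on the left is homogeneous of degree $k$. The kernel $H_i$ has norm $\beta^{-1/2}$ and has mean zero in each argument. So each factor has norm $1$ when $|\zeta|=\sqrt\beta$, and so does their tensor product. By \eqref{eq:dual} and Cauchy's estimate, $|p_k(z)|\le\gamma_2(P)\beta^{-k/2}$.

Let $\Delta$ be the least degree of a polynomial as in Theorem~\ref{thm:nw}. The polynomial $\sum_{k<\Delta}p_k$ must differ from $p$ by more than $1/15$ somewhere. Hence $\gamma_2(P)\sum_{k\ge\Delta}\beta^{-k/2}>1/15$, which gives
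\begin{equation}\label{eq:pattern}
\log\gamma_2(P)\ge\Omega\big(\sqrt{(u+1)(v+1)}\,\log\beta\big)-6.
\end{equation}

It remains to choose the parameters. If $b\ge8a$, take $u=\lfloor\sigma_{11}/g\rfloor$, $v=\lfloor\sigma_{10}/g\rfloor$ and $\beta=\lfloor b/a\rfloor-1$. Then $gh\le a$, so $g\beta h\le b-a\le\min\{\sigma_{01},\sigma_{00}\}$ and \eqref{eq:fit} holds. Moreover,
\[
n_1n_2\le(\sigma_{11}+g/2)(\sigma_{10}+g/2)=O\big(g^2(u+1)(v+1)\big).
\]
If $b<8a$, then $\log(2b/a)<4$. Let $\sigma_1\le\sigma_2$ be the two smallest entries of $\sigma$, so that $n_i=\sigma_i+g/2$. We may assume that $\sigma_2\ge2g$, since otherwise the conflict contributes $O(1)$ to $\mu(F)$. Take $\beta=2$ and $\{u,v\}=\{\lfloor\sigma_1/6g\rfloor,\lfloor\sigma_2/6g\rfloor\}$, with the first number in the position of $\sigma_1$. Then $g(h+\max\{u,v\})\le\sigma_2/2+g\le\sigma_2$, so \eqref{eq:fit} holds, and again $n_1n_2=O(g^2(u+1)(v+1))$. In both cases \eqref{eq:pattern} gives \eqref{eq:gamma}.

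\medskip\noindent\emph{Upper bound:}
By Newman's argument we may use shared randomness. The players first exchange $|x|$ and $|y|$. If there is no conflict with these weights, they are done. Otherwise let $m\ge1/2$ be the largest value of $\sqrt{n_1n_2}/g$ over such conflicts, and let $L=\log(2b/a)$. We give a protocol of cost $O(mL+\log n)$. As in \cite{HY26}, it applies amplitude estimation to the event that a random sample isolates one coordinate.

The players carry out the following for both $y'=y$ and $y'=\bar y$. Let $t=|x\setminus y'|$. This is $\tau_{10}$ or $\tau_{11}$, respectively, and it determines the table. The entry diagonally opposite to $t$ is $t+e$, where $e=|y'|-a\ge0$ is known. So the distance $d=|x\oplus y'|$ equals $2t+e$.

They begin with a standard rough estimate of $d$. For $j=1,\dots,\lceil\log n\rceil+1$, they compare the parities of $x$ and $y'$ on a random set of density $2^{-j}$. These differ with probability $(1-(1-2^{1-j})^d)/2$. This is at most $d2^{-j}$, and it is at least $1/4$ when $2^{j-1}\le d$. Let $J$ be the last $j$ for which the parities differ, or $0$ if there is none. With probability $0.95$, a suitable constant multiple $K$ of $2^J$ satisfies
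\[
d\le K\le O(\max\{d,1\}).
\]

Next, let $S$ contain each coordinate independently with probability $\theta$, and consider two events.
\begin{enumerate}
\item With $\theta=1/(16a)$: the set $S\cap x$ is a single coordinate, it lies in $x\setminus y'$, and $|S\cap y|\le\lceil b/a\rceil+1$.
\item With $\theta=1/(16K)$: the set $S\cap(x\oplus y')$ is a single coordinate, and it lies in $x\setminus y'$.
\end{enumerate}
Given $S$, the first event can be decided with bounded error using $O(L)$ bits: the players check the two sizes, and Alice sends a random hash of her coordinate into $O(b/a)$ values. The second can be decided using $O(1)$ bits, by Proposition~\ref{prop:hd1} and by computing $|S\cap x|-|S\cap y'|$ modulo $3$.

Each event has probability $p(t)=\theta t\,\omega(t)$ for a known function $\omega$. For the first event,
\[
\omega(t)=(1-\theta)^{a-1}\Pr[\Bin(\tau_{01},\theta)\le b'],
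\]
where $b'\ge b/a$ is a fixed integer and $\tau_{01}$ changes by $1$ when $t$ does. For the second, $\omega(t)=(1-\theta)^{2t+e-1}$. Consider the feasible $t\ge1$ with $2t+e\le K$. In both cases $\theta t\le1/16$, $1/2\le\omega\le1$ (by Markov's inequality in the first case), and consecutive values of $\omega$ differ by at most $2\theta$. Now
\[
p(t+1)-p(t)=\theta\big[\omega(t+1)+t\big(\omega(t+1)-\omega(t)\big)\big].
\]
So on this range, including $t=0$, we have
\begin{equation}\label{eq:slope}
p(t)\le\theta t,\qquad p(t+1)-p(t)\ge\theta/4.
\end{equation}

Let $\delta=c_0/m$ for a small constant $c_0$. For each event, the players publicly draw $M=\Theta(\delta^{-2})$ sets $S$. The fraction $\hat p$ of them for which the event holds satisfies $\E(\sqrt{\hat p}-\sqrt p)^2\le1/M$. They run the algorithm of Theorem~\ref{thm:bhmt} on these $M$ instances, with Alice holding the control register, and simulate it by Theorem~\ref{thm:oracle}(a). The median of $O(1)$ runs is within $\delta$ of $\sqrt{p(t)}$ with probability $0.95$. The cost is $O(L/\delta+\log M)=O(mL)$.

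With probability at least $0.7$, both rough estimates and all four fine estimates are correct. Assume that they are. Call a table a \emph{candidate} if it has the right weights, lies in the domain of $F$, satisfies both bounds $2t+e\le K$, and agrees with all four fine estimates to within $\delta$. The true table is a candidate. The players output the value of $F$ on any candidate.

Suppose that some candidate is in conflict with the true table. Choose $y'$ so that $n_1=(t+t')/2$, where $t$ is the true value and $t'$ is the candidate's. By \eqref{eq:table}, $n_2\ge\min\{a/2,\,n_1+e\}$. Also $K=O(n_1+e)$, since $d\le4n_1+e$ and $n_1\ge1/2$. So one of the two events has $1/\theta=O(n_2)$. For that event, \eqref{eq:slope} gives
\[
\frac{\theta g}4\le|p(t)-p(t')|\le2\delta\big(\sqrt{\theta t}+\sqrt{\theta t'}\big)\le4\delta\sqrt{\theta n_1}.
\]
Thus $g=O(\delta\sqrt{n_1n_2})$. For small $c_0$ this means that $\sqrt{n_1n_2}/g>m$, a contradiction.
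\end{proof}

The additive term cannot be dropped. As noted in \cite{GKS16}, $F$ may be an arbitrary function of $|x|$ and $|y|$, and then $\mu(F)=0$. For symmetric-xor functions, however, we can give a bound with no additive slack and for every error.

\begin{theorem}\label{thm:xor}
Let $f:\{0,1\}^n\to\{0,1\}$ be symmetric with $r=r(f)\ge1$, and let $F(x,y)=f(x\oplus y)$. For all $0<\eps\le1/3$,
\begin{align*}
\Qs_\eps(F),\ \Qp_\eps(F)&=\Theta\big(\min\{n,\ r+\log(1/\eps)\}\big),\\
\Q_\eps(F)&=\Theta\big(\min\{n,\ r+\log(n/\eps)\}\big).
\end{align*}
\end{theorem}
\begin{proof}\ \\
\noindent\emph{Lower bound:}
By the minimality of $r$, we have $r\le n/2$ and, after complementing $y$ if necessary, $f(r-1)\ne f(r+1)$. Take the table in which $r-1$ coordinates are split evenly between positions $10$ and $01$, and the rest are split evenly between $11$ and $00$. Subtracting $(1,-1,-1,1)$ gives a conflict with $g=1$ and $n_1\ge\lfloor(r-1)/2\rfloor+1/2\ge r/4$. So
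\begin{equation}\label{eq:mur}
\mu(F)\ge r/4.
\end{equation}
Theorem~\ref{thm:pi} now recovers the bound $\Qs(F)=\Omega(r)$ of \cite{ZS09}. We are done if $r>n/4$.

Otherwise let $\ell=\lfloor(n-2r+1)/2\rfloor\ge n/4$. For $u,v\in\{0,1\}^\ell$, take $x=(1^{r-1},u,u)$ and $y=(0^{r-1},v,v)$, padded with zeros. Their distance is $r-1+2|u\oplus v|\le n-r$. So $F$ equals $f(r-1)$ if $u=v$, and $f(r+1)$ otherwise. Thus $F$ contains equality on $\ell$ bits, up to negating the output, and $\Q(F)=\Omega(\log n)$.

It remains to show that equality needs $q\ge\frac14\log(1/\eta)-2$ qubits even with entanglement, where $\eta=\eps+2^{-\ell}$. This is probably folklore. In Proposition~\ref{prop:accept} all terms are nonnegative. So, writing $\bar A=\E_uA_u$ and $\bar B=\E_vB_v$, some term satisfies
\[
\E_u\bra\psi A_u\otimes B_u\ket\psi\ge\tfrac23\,4^{-q},\qquad\bra\psi\bar A\otimes\bar B\ket\psi\le\eta.
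\]
Let $\Pi$ project onto the eigenvalues of $\bar A$ that are at least $\sqrt\eta$. Splitting $\psi$ according to $\Pi$ gives
\[
\bra\psi A_u\otimes B_u\ket\psi\le2\bra\psi\Pi\otimes B_u\ket\psi+2\bra\psi(I-\Pi)A_u(I-\Pi)\otimes I\ket\psi.
\]
Since $\Pi\le\bar A/\sqrt\eta$ and $(I-\Pi)\bar A(I-\Pi)\le\sqrt\eta\,I$, the average of the right side is at most $4\sqrt\eta$. Hence $4^{-q}\le6\sqrt\eta$, as required.

\medskip\noindent\emph{Upper bound:}
Sending $x$ takes $n$ bits, and the bound on $\Q_\eps$ follows from the one on $\Qp_\eps$ by Newman's argument. So we prove that $\Qp_\eps(F)=O(r+\log(1/\eps))$. The first step is a reduction to $\HD_1$, similar to one in \cite{HR24}.

The players keep a list of sets, which initially holds only $[n]$. They remove a set $S$ from the list and ask whether $x$ and $y$ differ in at most one coordinate of $S$. If so, they learn whether that number is $0$ or $1$ by asking again with every coordinate doubled. If not, they split $S$ at random and add both parts to the list. They abort if more than $N$ splits are needed. This takes $O(N)$ calls to $\HD_1$, and unless they abort, they learn $d=|x\oplus y|$ exactly.

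Call a split good if both parts contain a difference. Each split is good with conditional probability at least $1/2$, and there are fewer than $\max\{d,1\}$ good splits in all. So if $d\le r$, the players abort with probability at most $\Pr[\Bin(N,1/2)<r]$. This is at most $\eps/2$ for some $N=O(r+\log(1/\eps))$.

They run this procedure on $(x,y)$ and on $(x,\bar y)$. Except with probability $\eps/2$, either they learn $d$, or $r<d<n-r$. In the latter case $f(d)$ is determined by the parity of $d$, which takes one bit to compute. Once the public coins are fixed, the two runs form a decision tree of depth $O(N)$ that calls $\HD_1$. By Proposition~\ref{prop:hd1} and Theorem~\ref{thm:oracle}(b), it can be evaluated with error $\eps/2$ using $O(r+\log(1/\eps))$ qubits.
\end{proof}

\section{Applications to Hamming Distance, Direct Sums and Fourier Analysis}

Sa\u{g}lam \cite{Sag18} proved that a classical public-coin protocol for $\HD_k$ with error $\eps$ needs $\Omega(k\log(k/\eps))$ bits when $k^2<\eps n$. For $k\le n/2-1$, the threshold function underlying $\HD_k$ has $r=k+1$. So Theorem~\ref{thm:xor} gives the quantum answer.

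\begin{corollary}\label{cor:hd}
For $1\le k\le n/2-1$ and $2^{-n}\le\eps\le1/3$, both $\Qp_\eps(\HD_k)$ and $\Qs_\eps(\HD_k)$ are $\Theta(k+\log(1/\eps))$.
\end{corollary}

For large $n$, the quantum saving is therefore a factor $\Theta(\log k)$ at constant error, and a factor $\Theta(k)$ at error $2^{-k}$.

Next, let $G^{\otimes k}$ be the task of computing $G$ on $k$ instances, with all the answers correct. Classically, this can cost $\Omega(k\log k)$ times as much as one instance \cite{BB19,HR24}. Theorem~\ref{thm:oracle}(b), applied to the tree that asks for the $k$ values in turn, rules this out for quantum protocols.

\begin{corollary}\label{cor:copies}
For every total or partial $G$ and every $0<\eps\le1/3$,
\[
\Qp_\eps(G^{\otimes k})=O\big((k+\log(1/\eps))\cdot\Qp(G)\big).
\]
\end{corollary}

Finally, we return to Fourier analysis. For symmetric $f$ with $r=r(f)>1$, the logarithm of the exact $L_1$ norm is $\Theta(r\log(n/r))$ \cite{AFH12}. Ada, Fawzi and Kulkarni \cite{AFK17} placed the logarithm of the approximate norm between $\Omega(r)-\frac12\log n$ and $O(r\log(n/r))$. Neither logarithm is needed.

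\begin{corollary}\label{cor:norm}
Let $f:\{0,1\}^n\to\{0,1\}$ be symmetric with $r(f)\ge1$. For all $0<\eps\le1/3$,
\[
\Omega(r(f))-O(1)\le\log\|\hat f\|_{1,\eps}\le O(r(f)+\log(1/\eps)).
\]
\end{corollary}
\begin{proof}
If $\varphi$ is within $\eps$ of $f$, then its Fourier expansion shows that $P(x,y)=\varphi(x\oplus y)$ has $\gamma_2(P)\le\|\hat\varphi\|_1$. The lower bound follows from \eqref{eq:gamma} and \eqref{eq:mur}.

For the upper bound, let $P(x,y)=\langle u_x,v_y\rangle$ be the acceptance matrix of the protocol in Theorem~\ref{thm:xor}, factored optimally. Then $\varphi(z)=\E_xP(x,x\oplus z)$ is within $\eps$ of $f$, and $\hat\varphi(S)=\langle\hat u(S),\hat v(S)\rangle$. The Cauchy--Schwarz inequality and Parseval's identity give $\|\hat\varphi\|_1\le\gamma_2(P)$. Now apply Proposition~\ref{prop:accept}.
\end{proof}

\begin{thebibliography}{GHYY24}

\bibitem[AA05]{AA05}
Scott Aaronson and Andris Ambainis.
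Quantum search of spatial regions.
{\em Theory of Computing}, 1:47--79, 2005.

\bibitem[ADS+26]{ADS+26}
Dong An, Dekuan Dong, Changpeng Shao, Yuxin Zhang, and Chenhao Zhao.
Transducer-based linear combination of unitaries: theory and applications.
arXiv:2609.40073, 2026.

\bibitem[AFH12]{AFH12}
Anil Ada, Omar Fawzi, and Hamed Hatami.
Spectral norm of symmetric functions.
In {\em APPROX-RANDOM}, 2012.

\bibitem[AFK17]{AFK17}
Anil Ada, Omar Fawzi, and Raghav Kulkarni.
On the spectral properties of symmetric functions.
arXiv preprint, April 2017.

\bibitem[AHL+14]{AHL+14}
Dorit Aharonov, Aram Harrow, Zeph Landau, Daniel Nagaj, Mario Szegedy, and Umesh Vazirani.
Local tests of global entanglement and a counterexample to the generalized area law.
In {\em FOCS}, 2014.

\bibitem[BB19]{BB19}
Eric Blais and Joshua Brody.
Optimal separation and strong direct sum for randomized query complexity.
In {\em CCC}, 2019.

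\bibitem[BCC+15]{BCC+15}
Dominic Berry, Andrew Childs, Richard Cleve, Robin Kothari, and Rolando Somma.
Simulating Hamiltonian dynamics with a truncated Taylor series.
{\em Physical Review Letters}, 114:090502, 2015.

\bibitem[BHMT02]{BHMT02}
Gilles Brassard, Peter H{\o}yer, Michele Mosca, and Alain Tapp.
Quantum amplitude amplification and estimation.
{\em Contemporary Mathematics}, 305:53--74, 2002.

\bibitem[BJ26]{BJ26}
Aleksandrs Belovs and Stacey Jeffery.
Space-efficient quantum error reduction without log factors.
{\em Quantum}, 2026. arXiv:2502.09249.

\bibitem[BJY24]{BJY24}
Aleksandrs Belovs, Stacey Jeffery, and Duyal Yolcu.
Taming quantum time complexity.
{\em Quantum}, 8:1444, 2024.

\bibitem[CCH+22]{CCH+22}
Sourav Chakraborty, Arkadev Chattopadhyay, Peter H{\o}yer, Nikhil Mande, Manaswi Paraashar, and Ronald de Wolf.
Symmetry and quantum query-to-communication simulation.
In {\em STACS}, 2022. arXiv:2012.05233.

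\bibitem[GHYY24]{GHYY24}
Ziyi Guan, Yunqi Huang, Penghui Yao, and Zekun Ye.
Quantum and classical communication complexity of permutation-invariant functions.
arXiv:2401.00454, 2024.

\bibitem[GKS16]{GKS16}
Badih Ghazi, Pritish Kamath, and Madhu Sudan.
Communication complexity of permutation-invariant functions.
In {\em SODA}, 2016.

\bibitem[HLW06]{HLW06}
Shlomo Hoory, Nathan Linial, and Avi Wigderson.
Expander graphs and their applications.
{\em Bulletin of the AMS}, 43(4):439--561, 2006.

\bibitem[HR24]{HR24}
Nathaniel Harms and Artur Riazanov.
Better boosting of communication oracles, or not.
arXiv:2410.00838, 2024.

\bibitem[HSZZ06]{HSZZ06}
Wei Huang, Yaoyun Shi, Shengyu Zhang, and Yufan Zhu.
The communication complexity of the Hamming distance problem.
{\em Information Processing Letters}, 99(4):149--153, 2006.

\bibitem[HY26]{HY26}
Yunqi Huang and Zekun Ye.
Quantum advantage of permutation-invariant functions in communication complexity.
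arXiv:2609.40116, 2026.

\bibitem[Kre95]{Kre95}
Ilan Kremer.
Quantum communication.
Master's thesis, Hebrew University, 1995.

\bibitem[LS09]{LS09}
Nati Linial and Adi Shraibman.
Lower bounds in communication complexity based on factorization norms.
{\em Random Structures \& Algorithms}, 34(3):368--394, 2009.

\bibitem[New91]{New91}
Ilan Newman.
Private vs.\ common random bits in communication complexity.
{\em Information Processing Letters}, 39(2):67--71, 1991.

\bibitem[NW99]{NW99}
Ashwin Nayak and Felix Wu.
The quantum query complexity of approximating the median and related statistics.
In {\em STOC}, 1999.

\bibitem[Raz03]{Raz03}
Alexander Razborov.
Quantum communication complexity of symmetric predicates.
{\em Izvestiya: Mathematics}, 67(1):145--159, 2003.

\bibitem[Sa\u{g}18]{Sag18}
Mert Sa\u{g}lam.
Near log-convexity of measured heat in (discrete) time and consequences.
In {\em FOCS}, 2018.

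\bibitem[She11]{She11}
Alexander Sherstov.
The pattern matrix method.
{\em SIAM Journal on Computing}, 40(6):1969--2000, 2011.

\bibitem[She13]{She13}
Alexander Sherstov.
Making polynomials robust to noise.
{\em Theory of Computing}, 9:593--615, 2013.

\bibitem[Sur24]{Sur24}
Daiki Suruga.
Matching upper bounds on symmetric predicates in quantum communication complexity.
{\em Quantum Information \& Computation}, 24(11--12):917--931, 2024.

\bibitem[ZS09]{ZS09}
Zhiqiang Zhang and Yaoyun Shi.
Communication complexities of symmetric XOR functions.
{\em Quantum Information \& Computation}, 9(3):255--263, 2009.

\end{thebibliography}

\end{document}
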